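\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref,geometry}
\title[Dispersion in random pore networks]{Central limit theorems and Saffman's logarithm for dispersion in random pore networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{remark}[equation]{Remark}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
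\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
We study a tracer carried by the Kirchhoff flow through a network of tubes
with independent random conductances on $\dZ^d$, $d\geq3$. We prove a
functional central limit theorem and determine the dispersion matrix at large
P\'eclet number. In units of the molecular diffusivity, it is of order
$\Pe\log\Pe$ along the flow and of order $\Pe$ across it, as predicted by
Saffman. Without molecular diffusion, the limit is still Gaussian, at the
anomalous rate $\sqrt{t\log t}$. The disorder need not be small. The main
ingredient is that the current in an edge of a random resistor network has a
H\"older continuous density, and that in at least one lattice direction this
density is positive at zero.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

Let each edge $e$ of $\dZ^d$, $d\geq3$, be a tube of unit length, with a random
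hydraulic conductance $\om_e$ and a cross section $A_e$. A mean pressure
gradient drives through this network a steady flow $q$, determined by
Kirchhoff's laws. Let $(X_t)_{t\geq0}$ be a particle which is carried along
each tube at velocity $q_e/A_e$ and which diffuses with molecular diffusivity
$\ka$. This is the standard network model of dispersion in a porous medium
\cite{AKRW,KRW,Sah}. If $U$ is the mean velocity, one expects that
\begin{equation}\label{eq:FCLT}\tag{FCLT}
  \Big(\frac{X_{nt}-Unt}{\sqrt n}\Big)_{t\geq0}
  \overset{\text{law}}{\underset{n\to\infty}{\longrightarrow}}
  \big(\sqrt{2D(\ka)}\,W_t\big)_{t\geq0},
\end{equation}
where $W$ is a standard Brownian motion. The problem is to find the behavior of
$D(\ka)$ when the P\'eclet number $\Pe=|U|/\ka$ is large.

Dimensional analysis suggests that $D(\ka)$ stays bounded as $\ka\to0$. De
Josselin de Jong \cite{JJ} and Saffman \cite{S59,S60} found in 1958--1960 that
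nearly stagnant tubes spoil this picture. A tube with a small current $q$ is
entered with a probability of order $|q|$, and is crossed in a time of order
$1/|q|$ unless diffusion is faster. If the currents have a positive density at
zero, then the second moment of the crossing time diverges logarithmically. For
the longitudinal and transverse coefficients, this leads to \emph{Saffman's law}
\begin{equation}\label{eq:S}\tag{S}
  D_L/\ka\asymp\Pe\log\Pe\quad\text{and}\quad D_T/\ka\asymp\Pe .
\end{equation}
The derivation assumes that the pressure is a linear function and that
successive tubes are independent. Neither is true for the Kirchhoff flow, in
which each current depends on all the conductances, with long range
correlations. Later theories take the law of the small currents and some form
of independence as inputs \cite{BG,PGD}, while network simulations are often
fitted by a power of $\Pe$ close to $1.2$ in an intermediate range \cite{BMB}.
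To our knowledge, \eqref{eq:S} has not been proved for the actual flow in a
random network.

In this work we prove it for independent, uniformly elliptic conductances with
a smooth density, for any contrast and any direction of the flow. We show in
Theorem \ref{th:main} that \eqref{eq:FCLT} holds and that
\begin{equation}\label{eq:main}
  D(\ka)=\gamma\log(1/\ka)\,U\otimes U+D_*+o(1)\quad\text{as }\ka\to0 .
\end{equation}
Here $\gamma>0$ is given by the density of the currents at zero, and $D_*$ is
positive definite on $U^\perp$. For $\ka=0$, Theorem \ref{th:anomalous} gives a
Brownian limit at the rate $\sqrt{n\log n}$.

The equation in each tube can be solved explicitly. This isolates the logarithm
and leaves a Poisson equation for a non-reversible random walk on the nodes,
whose Dirichlet form has weights close to $|q_e|/2$. Everything then depends on
how often the currents are small. We need the exact order of the probability
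that one current is small, and a better bound for two. The derivative of the
pressure with respect to $\om_f$ is proportional to $q_f$, so it degenerates
precisely on the events of interest. We get around this by varying conductances
along paths which follow the flow. This amounts to injecting current at a
prescribed vertex, and the resulting Jacobian is a Green matrix.

Let us situate the other tools. The corrector method goes back to Kipnis and
Varadhan \cite{KV}, see also \cite{KLO}. Kozma and T\'oth \cite{KT} proved the
central limit theorem for divergence-free walks with bounded elliptic rates and
no mean drift. Our rates are unbounded and degenerate and there is a mean drift,
which we treat by a lattice version of the argument used for time dependent
flows in \cite{FK,Feh}. The forward-backward martingale decomposition is due to
Lyons and Zheng \cite{LZ}, and to Wu \cite{Wu} without reversibility. Its use
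as a source of uniform integrability is taken from Cattiaux, Chafa\"{\i} and
Guillin \cite[Section 4]{CCG}. Moment bounds for the flow come from
quantitative homogenization \cite{GO,DGO,AN}. Finally, a logarithm with another
origin, the boundary layers at no-slip walls, is discussed in \cite{S60,KB}. It
is absent from the model considered here.

\textbf{Outline.} Section \ref{se:frame} defines the model and states the
results that we quote. Section \ref{se:law} concerns the law of the currents and
does not involve the tracer. In Section \ref{se:poisson} we solve the Poisson
equation uniformly in $\ka$. Section \ref{se:disp} contains the proof of
\eqref{eq:FCLT} and \eqref{eq:main}, and Section \ref{se:anom} treats $\ka=0$.

\section{The framework}\label{se:frame}

\begin{assumption}\label{as}
  We have $d\geq3$. The $\om_e$ are i.i.d., with a density $\rho\in C^2(\dR)$
  which is positive on $(\lambda,1)$ and zero elsewhere, for some
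  $\lambda\in(0,1)$. Moreover $A_e=A(\om_e)$ for a Borel function
  $A:[\lambda,1]\to[\lambda,1]$.
\end{assumption}

This is in force throughout. Poiseuille's law corresponds to $A(\om)=\sqrt\om$.
The constants $c,C>0$ may change from line to line and do not depend on
$\ka\in[0,1]$.

A \emph{flow} is an antisymmetric function $\theta$ on oriented edges, and
$\dv\theta(x):=\sum_{y\sim x}\theta(x,y)$. We write $\na f(x,y):=f(y)-f(x)$. A
\emph{cocycle} is a random function $f$ on $\dZ^d$ with $f(0)=0$ and $\na f$
stationary. For a stationary function $F$ on edges we set
\[
\langle F\rangle:=\sum_{i=1}^d\dE F(0,e_i)
\quad\text{and}\quad \|F\|_p:=\langle|F|^p\rangle^{1/p}.
\]
A \emph{plaquette} is a unit square of the lattice.

\subsection{The flow}

We fix a unit vector $\xi$. The first part of the following statement is due to
Gloria and Otto \cite{GO}. For the second part, on the flux corrector, see
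\cite{DGO,AN}.

\begin{theorem}[Stationary correctors]\label{th:GO}
  There is a stationary field $\varphi$, with all moments finite, such that
  \[
  u(x):=\xi\cdot x+\varphi(x),\qquad J:=\na u,\qquad q:=\om J
  \]
  satisfy $\dv q=0$. The mean of $q$ is $\bar q=\bar\om\xi$ for a constant
  $\bar\om>0$. Moreover, there is a stationary field $(\sigma_P)$ on plaquettes,
  with all moments finite, such that $q-\bar q$ is the sum over $P$ of the
  circulations of strength $\sigma_P$ around $P$.
\end{theorem}

The pressure is $-u$. The mean volume per node and the mean velocity are
\[
v:=\langle A\rangle\quad\text{and}\quad U:=\bar q/v .
\]
Let $G$ be the Green function of $-\dv\om\na$. This operator is bounded by
$4d$, so that $G\geq(4d)^{-1}$ as a quadratic form. By \cite{Del}, uniformly in
$\om$, harmonic functions satisfy an interior H\"older estimate and
\begin{equation}\label{eq:green}
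  G(x,y)\leq C(1+|x-y|)^{2-d}.
\end{equation}
For an edge $f=(a,b)$ let $G_f:=G(\cdot,b)-G(\cdot,a)$ and
$K(e,f):=\na G_f(e)$. If $\om_f$ is replaced by $\om_f+t\in[\lambda,1]$, then
$J$ is replaced by
\begin{equation}\label{eq:rank}
  J^t_e=J_e-\frac{t\,J_f\,K(e,f)}{1+tK(f,f)},
  \quad\text{and in particular}\quad J_f^t=\frac{J_f}{1+tK(f,f)} .
\end{equation}
Since $0\leq K(f,f)\leq1/\om_f$, the denominator lies in $[\lambda,1/\lambda]$.
Formula \eqref{eq:rank} is the rank one resolvent identity. It holds for the
approximations of $J$ with a massive term and passes to the limit. We may thus
define $J$ on a set of full measure which is stable under changes of finitely
many conductances, with \eqref{eq:rank} valid everywhere on this set.

\begin{lemma}[Adjacent edges]\label{le:adj}
  If $e\neq f$ share a vertex, then $|K(e,f)|\geq c$.
\end{lemma}

\begin{proof}
  Let $f=(a,b)$ and $e=(y,b)$. The function $G_f$ is harmonic off $\{a,b\}$ and
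  vanishes at infinity, with $G_f(b)\geq0$ and $G_f(b)-G_f(a)\geq1/(2d)$. Hence
  $G_f(b)-G_f(y)$ is at least $1/(2d)$ times the probability that the walk with
  conductances $\om$, started at $y$, hits $a$ before $b$. There is a path of
  length at most four from $y$ to $a$ which avoids $b$.
\end{proof}

\subsection{The tracer}

For $\ka>0$, the tracer is the diffusion on the union of the tubes whose
generator acts on the tube from $x$ to $y$, parametrized by $z\in[0,1]$, as
\[
Lw=\ka w''+\frac{q(x,y)}{A_{xy}}\,w' .
\]
At each node, $w$ is continuous and $\sum_{y\sim x}A_{xy}w_{xy}'(0)=0$. See
\cite{FS} for the construction and for It\^o's formula. For $\ka=0$, the tracer
moves at velocity $q/A$ and chooses at each node an outgoing tube with
probability proportional to its current. We take $X_0=0$. All limit theorems
are under the joint law of the network and the tracer.

Let $\ka>0$, and set on each oriented edge
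\[
\alpha:=\frac q{\ka A},\qquad
k(z):=\frac{e^\alpha-e^{\alpha z}}{e^\alpha-1},\qquad
s:=\frac q2\coth\frac\alpha2,\qquad
\beta:=\frac12\coth\frac\alpha2-\frac1\alpha .
\]
For $\ka=0$ set $s:=|q|/2$ and $\beta:=\frac12\operatorname{sign}q$. We shall
see that $q\neq0$ a.s. In both cases $s$ is symmetric, $\beta$ is
antisymmetric, and
\begin{equation}\label{eq:sbeta}
  |q|/2\leq s\leq|q|/2+\ka,\qquad|\beta|\leq1/2,\qquad s-\ka A=\beta q .
\end{equation}
Define the rates $c(x,y):=s(x,y)+q(x,y)/2\in[0,2s(x,y)]$, and
\[
\cL f(x):=\sum_{y\sim x}c(x,y)\na f(x,y),\qquad
\pi(x):=\sum_{y\sim x}c(x,y),\qquad
V(x):=\sum_{y\sim x}A_{xy}\big(\tfrac12+\beta(x,y)\big).
\]
For $\ka>0$, an integration by parts in the tube from $x$ to $y$ gives
\begin{equation}\label{eq:tube}
  \int_0^1\!Ak\,Lw\,dz=c(x,y)\big(w(1)-w(0)\big)-\ka Aw'(0).
\end{equation}
Sum this identity over $y$. It shows that, starting from $x$, the first other
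node reached by the tracer is $y$ with probability $c(x,y)/\pi(x)$, and that the
mean occupation measure before that time is $\pi(x)^{-1}Ak\,dz$. Since
$\int_0^1k=\frac12+\beta$, the mean duration of this move is $V(x)/\pi(x)$. The
formulas for the exit law and for the mean duration also hold for $\ka=0$.

Let $(Y_t)_{t\geq0}$ be the walk with generator $\cL$ which visits the same
sequence of nodes as the tracer, with its own exponential holding times. Let
$T_t$ be the total duration, for the tracer, of the moves made by $Y$ up to
time $t$. Thus
\[
X_{T_t}=Y_t .
\]
Since $\dv q=0$, the counting measure is invariant for $Y$, and the reversed
walk has rates $c(y,x)$. Since moreover $\dE\pi(0)<\infty$ and $s>0$, the walk
does not explode, and the environment seen from $Y_t$ is stationary and ergodic
\cite[Chapter 3]{KLO}. In particular $T_t/t\to\dE V(0)=v$ a.s.

\section{The law of the currents}\label{se:law}

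\subsection{The pressure is not flat}

We first look for currents which are not too small at a moderate distance from
the origin. What matters is that the tail of this distance decays faster than
$e^{-Cn^2}$. The proof is an iteration over scales in the manner of
\cite{AL,AS}.

\begin{lemma}[Currents on half-lines]\label{le:flat}
  There are random variables $r\geq1$, $\Theta>0$ and $i\in\{1,\dots,d\}$, with
  $\dP(r>n)\leq Ce^{-cn^d}$ and $\dE\Theta^{-p}<\infty$ for all $p$, such that
  for $|x|_\infty\leq1$ each of the two segments $x\pm[0,r]e_i$ contains an
  edge with $|J|\geq\Theta$.
\end{lemma}

\begin{proof}
  Let $B_n$ be the ball of radius $n$ and let $\ep>0$. Call $n$ \emph{good} if
  for every $\om$-harmonic $h$ in $B_n$ with $|h|\leq1$, there is a classical
  harmonic function $H$ such that $|h(\lfloor x\rfloor)-H(x)|\leq\ep$ for
  $|x|\leq n/2$. We claim that
  \begin{equation}\label{eq:good}
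    \dP(n\text{ is not good})\leq C_\ep e^{-c_\ep n^d}.
  \end{equation}
  Let $u_j$ be the function $u$ for $\xi=e_j$. Almost surely, as $n\to\infty$,
  we have $\max_{B_n}|u_j-x_j|=o(n)$, the averages of $|\na u_j|^4$ over $B_n$
  stay bounded, and the rescaled flows $\om\na u_j$ converge weakly to
  $\bar\om e_j$. By Egorov's theorem this holds uniformly on a compact set
  $\Omega_0$ of probability at least $1/2$.

  Suppose that $\om_n$ differs from some $\om'_n\in\Omega_0$ on $o(n^d)$ edges
  of $B_n$, and that $h_n$ is $\om_n$-harmonic in $B_n$ and bounded by $1$. By
  the H\"older and Caccioppoli estimates, along a subsequence, the rescaled
  $h_n$ converge locally uniformly to some $H$, their gradients converge weakly,
  and their flows converge weakly to a divergence-free field $F$. By H\"older's
  inequality, $(\om_n-\om_n')\na u_j(\om'_n)$ tends to zero in mean square over
  $B_n$. We can therefore apply the div-curl lemma to the product
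  $\om_n\na h_n\cdot\na u_j(\om_n')$ in two ways, and get
  $F_j=\bar\om\,\partial_jH$. Thus $H$ is harmonic. Arguing by contradiction, we
  find $\de>0$ such that a large $n$ is good whenever $\om$ differs from an
  element of $\Omega_0$ on at most $\de n^d$ edges of $B_n$. Concentration for
  the Hamming distance \cite{McD} gives \eqref{eq:good}.

  Say that $u$ has \emph{slope $p$ at scale $n$} if $|u-l|\leq\eta n|p|$ on
  $B_n$ for an affine function $l$ with gradient $p\neq0$. Suppose that this
  holds for a large good $n$, and that $\ep\leq\eta/4$. Then $u$ is within
  $2\ep n|p|$ of a harmonic function $H$, and $|H-l|\leq2\eta n|p|$ on
  $B_{n/2}$. Let $l'$ be the tangent of $H$ at $0$, with gradient $p'$. For
  $\vartheta\leq1/4$,
  \[
  |p'-p|\leq C\eta|p|\quad\text{and}\quad
  \max_{B_{\vartheta n}}|u-l'|\leq(C\eta\vartheta^2+2\ep)\,n|p| .
  \]
  Choose $\eta$ and $\vartheta$ small in terms of $d$, and
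  $\ep=\eta\vartheta/8$. Then $|p'|\geq|p|/2$, and $u$ has slope $p'$ at scale
  $\vartheta n$.

  Consider the scales $\vartheta^{-j}$ above a large constant. Let $r$ be the
  first one such that all larger ones are good. Let $R\geq r$ be the first one
  with $\max_{B_R}|\varphi|\leq\eta R$. By \eqref{eq:good} and Theorem
  \ref{th:GO}, $r$ has the stated tail and $R$ has all its moments. At scale $R$
  the slope is $\xi$, so that at scale $r$ there is a slope $p$ with
  $|p|\geq1/R$. Choose $i$ with $|p_i|\geq|p|/\sqrt d$. Then
  \[
  |u(x\pm\lfloor r/2\rfloor e_i)-u(x)|
  \geq\Big(\frac1{3\sqrt d}-2\eta\Big)r|p|\geq cr/R,
  \]
  and we may take $\Theta=c/R$.
\end{proof}

\subsection{Injecting current at a vertex}

Let $m(x):=\max_{y\sim x}|J(x,y)|$. The next lemma says that the value of $u$ at
$x$ is spread out on the scale $m(x)$, jointly for many vertices.

\begin{lemma}[Joint law of the pressures]\label{le:joint}
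  Let $S$ be a set of $N$ vertices and let $o\notin S$. Assume that
  $S\cup\{o\}$ is connected, and that there is a unit lattice vector $\hat e$
  with $(x-o)\cdot\hat e\leq0$ for all $x\in S$. Set
  $\Phi:=(u(x)-u(o))_{x\in S}$. Then for every Borel set $B\subset\dR^S$ and all
  numbers $t_x>0$,
  \[
  \dP\big(\Phi\in B\text{ and }m(x)\geq t_x\text{ for all }x\in S\big)
  \leq e^{CN^2}\,|B|\prod_{x\in S}t_x^{-1}.
  \]
\end{lemma}

\begin{proof}
  Consider the matrix $M(x,z):=G(x,z)-G(o,z)$, with $x,z\in S$. Let $h(x)$ be
  the probability that the walk with conductances $\om$, started at $o$, first
  hits $S$ at $x$. Then $M=(I-\one h^{\top})G|_{S\times S}$. The walk makes
  $C_1N$ steps in the direction $\hat e$ with probability at least $e^{-CN}$.
  From there, by \eqref{eq:green}, it avoids $S$ with probability at least $1/2$
  if $C_1$ is large. Hence $1-\sum_xh(x)\geq e^{-CN}$. Together with
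  $G\geq(4d)^{-1}$ this gives
  \[
  \det M\geq e^{-CN}\quad\text{and}\quad\|M^{-1}\|\leq e^{CN}.
  \]
  We may thus fix $n=e^{C_2N}$ so large that any matrix whose entries are within
  $O(1/n)$ of those of $M$ has a determinant of modulus at least $e^{-CN}$.

  Suppose that $m(z)\geq t_z$. We claim that there is a simple path $\Gamma_z$
  from $z$ to a vertex $z'$ with $|z'-o|\geq n$, along which
  $J\geq ct_zn^{-d}$. Indeed, let $Z$ be the set of vertices which can be
  reached from $z$ along oriented edges with $q\geq\tau>0$. Since $u\geq u(z)$
  on $Z$, the flow into $z$ comes from outside $Z$, and it is at least
  $\lambda t_z$. If $Z\subset o+B_n$, at least this much must leave $Z$, through
  at most $Cn^d$ edges with $q<\tau$. This is impossible for
  $\tau=ct_zn^{-d}$, which proves the claim. We stop $\Gamma_z$ when it leaves
  $o+B_n$.

  By \eqref{eq:rank}, $\partial\Phi_x/\partial\om_f=-J_f(G_f(x)-G_f(o))$. The
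  following sum is therefore telescopic:
  \[
  \sum_{f\in\Gamma_z}\frac1{J_f}\frac{\partial\Phi_x}{\partial\om_f}
  =M(x,z)-G(x,z')+G(o,z')=M(x,z)+O(1/n).
  \]
  Take the determinant in $(x,z)$ and expand it by multilinearity. We find edges
  $f_z\in\Gamma_z$, necessarily distinct, such that
  \begin{equation}\label{eq:jac}
    \Big|\det\Big(\frac{\partial\Phi_x}{\partial\om_{f_z}}\Big)_{x,z\in S}\Big|
    \geq e^{-CN}(cn^{-2d})^N\prod_zt_z\geq e^{-CN^2}\prod_zt_z .
  \end{equation}
  There are at most $(Cn^d)^N\leq e^{CN^2}$ possible families $(f_z)$. Fix one,
  and condition on the other conductances. By the rank $N$ resolvent identity,
  the coordinates of $\Phi$ are quotients of polynomials of degree at most $N$
  in the variables $\om_{f_z}$. By B\'ezout's theorem, each value of $\Phi$ has
  at most $N^N$ regular preimages. By the area formula, the conditional
  probability that $\Phi\in B$ and \eqref{eq:jac} holds is at most
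  $\|\rho\|_\infty^NN^Ne^{CN^2}|B|/\prod_zt_z$. It remains to sum over $(f_z)$.
\end{proof}

\begin{proposition}[Two small currents]\label{pr:two}
  If $f\neq f'$ are two sides of a plaquette, then
  \[
  \dE\big[(|J_f|+|J_{f'}|)^{-p}\big]<\infty\quad\text{for all }0<p<2 .
  \]
\end{proposition}

\begin{proof}
  We may assume that $0$ is a corner. Remove a side other than $f$ and $f'$, to
  obtain a path $(x_0,x_1,x_2,x_3)$, and let $o:=x_0$. Fix a small $\ep>0$. We
  first show that, for all $\tau,\de_1,\de_2,\de_3>0$ and $n\geq1$,
  \begin{equation}\label{eq:three}
    \dP\big(|J(x_{l-1},x_l)|\leq\de_l\text{ for }l=1,2,3,\ r\leq n,\
    \Theta\geq\tau\big)
    \leq e^{C_\ep n^2}\prod_{l=1}^3
    \Big(\frac{\de_l}\tau+\Big(\frac{\de_l}\tau\Big)^{1-\ep}\Big).
  \end{equation}
  Fix the direction $i$ of Lemma \ref{le:flat}. From each of $x_1,x_2,x_3$ draw
  a half-line parallel to $e_i$, pointing away from the plaquette. Stop it at
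  the first vertex where $m\geq\tau$, which happens within $n$ steps. Fix the
  lengths of these three branches, and let $S$ be their union. The branches are
  disjoint and, with the path, they form a tree rooted at $o$. Lemma
  \ref{le:joint} applies, with $\hat e$ parallel to the plaquette, orthogonal
  to $e_i$, and pointing outward at $o$. The change of variables from $\Phi$ to
  the increments of $u$ along the tree preserves volume.

  Let $x_l=a_0,\dots,a_b$ be one branch. If $b=0$, it contributes a factor
  $2\de_l/\tau$ to the bound of Lemma \ref{le:joint}. If $b\geq1$, we fix powers
  of two $t_0,\dots,t_{b-1}$ with $t_j\leq m(a_j)<2t_j$, and we set
  $t_{-1}:=\de_l$ and $t_b:=\tau$. The increment of $u$ on the edge leading to
  $a_j$ is at most $2\min(t_{j-1},t_j)$ in modulus. With $y_j:=t_{j-1}/t_j$, the
  branch then contributes at most
  \[
  \prod_{j=0}^b4\min(1,y_j)
  \leq4^{b+1}\Big(\frac{\de_l}\tau\Big)^{1-\ep}\prod_{j=0}^b\min(y_j,1/y_j)^\ep .
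  \]
  The sum of the last product over $t_0,\dots,t_{b-1}$ is at most $C_\ep^b$. We
  have used here that $m>0$ a.s. This holds because, by \eqref{eq:rank} and
  Lemma \ref{le:adj}, an edge adjacent to an edge with nonzero current has a.s.\
  a nonzero current. Summing over $i$ and over the lengths proves
  \eqref{eq:three}.

  Now take $\de_l=\de$ for the sides $f$ and $f'$, $\de_l=\de^{-\ep}$ for the
  third side, $\tau=\de^\ep$, and $n=(\log1/\de)^{2/5}$. Then
  $e^{C_\ep n^2}=\de^{-o(1)}$ as $\de\to0$. Since $d\geq3$, the probability of
  $r>n$ is smaller than any power of $\de$. So are the probabilities that
  $\Theta<\tau$ and that $|J|>\de^{-\ep}$ on the third side. Hence
  $\dP(|J_f|\leq\de,|J_{f'}|\leq\de)\leq C_\ep\de^{2-7\ep}$.
\end{proof}

\subsection{The density at zero}

\begin{proposition}[Regularity]\label{pr:dens}
  Let $e=(0,e_i)$. Conditionally on $\om_e$, the current $q_e$ has a density
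  $g_i(\cdot\,|\,\om_e)$, and
  $\dE\|g_i(\cdot\,|\,\om_e)\|_{C^{1/2}(\dR)}<\infty$.
\end{proposition}

\begin{proof}
  Take a plaquette containing $e$, let $f$ and $f'$ be its sides adjacent to
  $e$, and set $m_e:=|J_f|+|J_{f'}|$. Write $1=w(J_{f'}/J_f)+\tilde
  w(J_f/J_{f'})$, where $w$ and $\tilde w$ are smooth, nonnegative and supported
  in $[-2,2]$. By symmetry we only treat the first term. Freeze all conductances
  but $\om_f$, and suppose that $w\neq0$ for some value of $\om_f$, which we
  take as the base point in \eqref{eq:rank}. Then
  \begin{equation}\label{eq:fiber}
    \frac{J_{f'}^t}{J_f^t}=\frac{J_{f'}}{J_f}\big(1+tK(f,f)\big)-tK(f',f)
    \quad\text{and}\quad
    \frac{dq_e^t}{dt}=-\frac{\om_eJ_fK(e,f)}{(1+tK(f,f))^2}.
  \end{equation}
  The ratio is affine with bounded coefficients, so that $m_e$ is comparable to
  $|J_f|$ for all $t$. By Lemma \ref{le:adj}, $|dq_e^t/dt|$ is also comparable
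  to $|J_f|$, and its logarithmic derivatives are bounded. Two integrations by
  parts against the $C^2$ function $\rho w$ bound the conditional expectation of
  $we^{\mathrm izq_e}$ by $C\min(1,|zm_e|^{-2})$. Proposition \ref{pr:two} now
  gives
  \[
  \dE\big|\dE(e^{\mathrm izq_e}\,|\,\om_e)\big|\leq C(1+|z|)^{-7/4},
  \]
  and we conclude by Fourier inversion.
\end{proof}

The constant in \eqref{eq:main} is
\begin{equation}\label{eq:gamma}
  \gamma:=\frac1v\sum_{i=1}^d\dE\big[A_{0,e_i}^2\,g_i(0\,|\,\om_{0,e_i})\big].
\end{equation}

\begin{proposition}[Positivity]\label{pr:pos}
  We have $\gamma>0$ for every direction $\xi$.
\end{proposition}

\begin{proof}
  Suppose first that, for some $e=(0,e_i)$, the current $q_e$ takes both signs
  with positive probability. By the Efron--Stein inequality there is an edge $f$
  such that resampling $\om_f$ changes this sign with positive probability. By
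  \eqref{eq:rank}, $f\neq e$, and with positive probability the function
  $\om_f\mapsto q_e$ has a simple zero in $(\lambda,1)$. As $\rho>0$ there,
  Fatou's lemma gives $\liminf_{\de\to0}\de^{-1}\dP(|q_e|\leq\de)>0$. Hence
  $\gamma>0$. By symmetry this applies whenever $\xi_i=0$.

  It remains to exclude that every component of $J$ has a constant sign. After
  reflections we may then assume that $J(x,x+e_i)\geq0$ a.s.\ for all $i$. Let
  $\cK$ be the closure, for the product topology, of the set of pairs
  $(\om,tJ)$ with $t>0$ and $(\om,J)$ in the support of its law. All elements of
  $\cK$ have nonnegative components. The set $\cK$ is stable under translations.
  It is also stable under the changes \eqref{eq:rank}, since $K$ is continuous
  in $\om$ by \eqref{eq:green}. Letting $t$ take both signs in \eqref{eq:rank}
  and using Lemma \ref{le:adj}, we obtain on $\cK$
  \begin{equation}\label{eq:comp}
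    |J_e|\geq c|J_f|\quad\text{for adjacent $e$ and $f$,}
  \end{equation}
  as long as $\om_f$ stays in a fixed compact subset of $(\lambda,1)$.

  Fix $a\in(\lambda,1)$. Take $\om$ closer and closer to $a$ on larger and
  larger balls, and normalize $J(0,e_1)$ to $1$. By \eqref{eq:comp} there is a
  limit point in $\cK$, with $\om\equiv a$ and $J\neq0$. Its components are
  nonnegative harmonic functions, hence constants. We write $(a,p)\in\cK$, where
  $p\in\dR^d\setminus\{0\}$.

  We claim that $(b,p')\in\cK$ for every $b\in(\lambda,1)$, where
  $p':=(ap_1/b,p_2,\dots,p_d)$. Give the conductance $b$ to the edges of the
  slab $\Lambda:=[0,n]\times[-n^3,n^3]^{d-1}$, and let $(\om,J)\in\cK$ be the
  result. Let $\zeta$ be a cutoff equal to $1$ on $[-n^3,n^3]^d$, vanishing at
  distance $n^2$ from this cube, with gradient $O(n^{-2})$. Set
  $h(x):=\min(x_1^+,n)\zeta(x)$ and
  \[
  \tilde u:=p\cdot x+(p'_1-p_1)h,\qquad
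  \tilde q:=ap+(b-a)\sum_{i\geq2}p_i\,(\na_1h\;e_i-\na_ih\;e_1).
  \]
  The last bracket denotes the flow made of circulations of strength $h$ around
  the plaquettes parallel to $(e_1,e_i)$, so that $\dv\tilde q=0$. The
  difference $\om\na\tilde u-\tilde q$ is $O(1)$ on the faces of $\Lambda$ and
  on a ring of thickness $n$ and width $n^2$. It is $O(1/n)$ on the rest of the
  support of $\na\zeta$, and zero elsewhere. Its squared $\ell^2$ norm is thus
  $O(|\Lambda|/n)$. By the energy estimate the same bound holds for
  $J-\na\tilde u$. Since $\na\tilde u=p'$ in $\Lambda$, suitable translates of
  $(\om,J)$ converge to $(b,p')$, which proves the claim.

  Apply the claim again in the direction $e_2$, with $a$ and $b$ exchanged. We
  get $(a,p'')\in\cK$ with $p''_1=ap_1/b$ and $p''_2=bp_2/a$. For $b\neq a$,
  iterating this step contradicts \eqref{eq:comp}.
\end{proof}

\section{Solving the Poisson equation on the nodes}\label{se:poisson}

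In this section $\ka\in[0,1]$. The Dirichlet form of a cocycle is
$\cE(f):=\langle s(\na f)^2\rangle$. For $\ka=0$ the weight $1/s$ is not
integrable, but a weak edge can be bypassed.

\begin{lemma}[Detours]\label{le:detour}
  For every cocycle $f$ we have $\|\na f\|_{5/4}^2\leq C\cE(f)$. Every
  stationary flow $\theta\in\dL^5$ has the same divergence as a stationary flow
  $\tilde\theta$ with $\langle\tilde\theta^2/s\rangle\leq C\|\theta\|_5^2$.
\end{lemma}

\begin{proof}
  Attach a plaquette to each edge $e$, in a translation invariant way. It
  provides two routes between the endpoints of $e$. Choose the one on which the
  minimum of $|q|$ is larger, and call $\mu_e$ this minimum. If $\mu_e\leq\de$,
  then $|q|\leq\de$ on $e$ and on another side of the plaquette. Hence
  $\dE\mu_e^{-5/3}<\infty$ by Proposition \ref{pr:two}. On the route
  $s\geq\mu_e/2$, and each edge belongs to a bounded number of routes. Write
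  $\na f(e)$ as a sum along the route, and define $\tilde\theta$ by sending
  $\theta(e)$ along the route. Both bounds follow from H\"older's inequality.
\end{proof}

We call a family of processes \emph{$C$-tight} if it is tight and all its limit
points are continuous.

\begin{lemma}[Forward-backward decomposition]\label{le:fb}
  Let $\theta\in\dL^5$ be a stationary flow and let
  $I_t:=\int_0^t\dv\theta(Y_r)\,dr$. Then $\dE I_t^2\leq Ct\|\theta\|_5^2$, the
  family $(I_t^2/t)_{t\geq1}$ is uniformly integrable, and the processes
  $(I_{nt}/\sqrt n)_{t\geq0}$ are $C$-tight.
\end{lemma}

\begin{proof}
  Let $F:=\tilde\theta/s$, and let $\Sigma_t$ be the sum of $F$ over the jumps
  of $Y$ up to time $t$. Set
  \[
  M_t:=\Sigma_t-\int_0^t\sum_yc(Y_r,y)F(Y_r,y)\,dr,\qquad
  M_t^*:=-\Sigma_t-\int_0^t\sum_yc(y,Y_r)F(Y_r,y)\,dr .
  \]
  Then $M$ is a martingale with stationary ergodic increments and variance
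  $2t\langle\tilde\theta^2/s\rangle$. As $F$ is antisymmetric, $M^*$ read
  backward in time is the corresponding martingale of the reversed walk. Since
  $c(x,y)+c(y,x)=2s(x,y)$, we have $I_t=-\frac12(M_t+M_t^*)$. Both martingales
  satisfy the functional central limit theorem, with convergence of the
  variances. They thus have the three stated properties, and so does $I$.
\end{proof}

\begin{lemma}[Sources]\label{le:source}
  Let $\ell\in\dR^d$. Each of $V-v$ and $\cL(\ell\cdot x)-\ell\cdot\bar q$ is the
  divergence of a stationary flow. These flows are bounded in $\dL^5$, and they
  converge in $\dL^5$ as $\ka\to0$ to their values at $\ka=0$.
\end{lemma}

\begin{proof}
  We have
  \begin{align*}
    V(x)&=\dv(A\beta)(x)+\frac12\sum_{y\sim x}A_{xy},\\
    \cL(\ell\cdot x)&=\dv\big(s\na(\ell\cdot x)\big)
    +\frac12\sum_i\ell_i\big(q(x,x+e_i)+q(x-e_i,x)\big).
  \end{align*}
  The first terms are handled by \eqref{eq:sbeta} and dominated convergence. The
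  second terms do not depend on $\ka$. The centered field
  $q(x,x+e_i)-\bar q_i$ is a sum of discrete derivatives of $\sigma$. The
  centered field $A_{x,x+e_i}-\dE A$ is bounded and i.i.d. Up to a sign, it is
  the divergence of its convolution with the gradient of the Green function of
  $\dZ^d$. This gradient is square summable since $d\geq3$, so the convolution
  has all its moments.
\end{proof}

As $Y_t-\int_0^t\cL x(Y_r)\,dr$ is a martingale with variance $O(t)$, the last
two lemmas give
\begin{equation}\label{eq:tight}
  \big((Y_{nt}-nt\bar q)/\sqrt n\big)_{t\geq0}\quad\text{is $C$-tight.}
\end{equation}

\begin{proposition}[Correctors]\label{pr:poisson}
  Let $\theta\in\dL^5$ be a stationary flow. There is a unique cocycle $\chi$
  such that $\cE(\chi)<\infty$, $\dE\na\chi=0$ and $\cL\chi=\dv\theta$. It
  satisfies
  \begin{equation}\label{eq:energy}
    \cE(\chi)=\langle\theta\,\na\chi\rangle\leq C\|\theta\|_5^2,
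  \end{equation}
  and $n^{-1/2}\sup_{t\leq n}|\chi(Y_t)|\to0$ in probability.
\end{proposition}

\begin{proof}
  \emph{Existence.} Let $\chi_\ep:=-(\ep-\cL)^{-1}\dv\theta$, a stationary field
  in $\dL^2$. By stationarity and Fatou's lemma,
  $\cE(\chi_\ep)\leq-\dE[\chi_\ep\cL\chi_\ep]$. With Lemma \ref{le:detour},
  \[
  \ep\,\dE\chi_\ep^2+\cE(\chi_\ep)\leq\langle\theta\,\na\chi_\ep\rangle
  \leq C\|\theta\|_5\,\cE(\chi_\ep)^{1/2}.
  \]
  Hence $\ep\chi_\ep\to0$ in $\dL^2$, and along a subsequence $\na\chi_\ep$
  converges weakly in $\dL^{5/4}$ to some $\na\chi$, which has mean zero and
  satisfies $\cE(\chi)\leq C\|\theta\|_5^2$. The equation passes to the limit
  since the rates belong to $\dL^5$.

  \emph{Smallness along the walk.} Let $\chi$ be any solution. The $\dL^1$
  ergodic theorem gives
  \begin{equation}\label{eq:sub}
    \dE|\chi(x)|=o(|x|).
  \end{equation}
  This is not enough, since $Y_t$ is at distance of order $t$. We use the
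  equation in the direction of $\bar q$. It reads
  $\frac12\sum_yq(x,y)\na\chi(x,y)=\dv(\theta-s\na\chi)(x)$. A circulation
  around a plaquette contributes to the left side a function on the four corners
  with sum zero. This function is the divergence of a flow on the plaquette,
  linear in $\na\chi$. Since $\sigma\in\dL^5$ and $\na\chi\in\dL^{5/4}$, we
  obtain a stationary flow $F\in\dL^1$ such that
  \begin{equation}\label{eq:drift}
    \frac12\sum_i\bar q_i\big(\chi(x+e_i)-\chi(x-e_i)\big)=\dv F(x).
  \end{equation}
  Let $\eta$ be smooth and compactly supported, with $\sum_x\eta(x-z)=1$ for all
  $z\in\dR^d$. Put $R:=\lceil\sqrt t\rceil$ and
  $\chi^R(z):=R^{-d}\sum_x\eta((x-z)/R)\chi(x)$. In $\bar q\cdot\na\chi^R(z)$,
  replace the derivatives of the kernel by centered differences. The error is
  $O(R^{-2})$ in $\dL^1$. By \eqref{eq:drift} and summation by parts, what
  remains is $1/R$ times a weighted average of $F-\dE F$ on the scale $R$. By
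  the ergodic theorem, $\dE|\bar q\cdot\na\chi^R(z)|=o(1/R)$ uniformly in $z$.
  Integrating from $0$ to $t\bar q$ and using \eqref{eq:sub} at both ends, we
  get for each fixed $a>0$
  \[
  \max_{|y-t\bar q|\leq a\sqrt t}\dE|\chi(y)|=o(\sqrt t).
  \]
  The law of the pair $(Y_t-Y_0,\chi(Y_t)-\chi(Y_0))$ is unchanged if $Y_0$ is
  chosen uniformly in the ball of radius $\sqrt t$. For this starting law,
  given $\om$, the walk is at a given vertex with probability at most
  $Ct^{-d/2}$, because the counting measure is invariant. The last display,
  \eqref{eq:sub} and \eqref{eq:tight} thus show that $\chi(Y_t)/\sqrt t\to0$ in
  probability.

  Now write $\chi(Y_t)=M_t+I_t$, where $I$ is as in Lemma \ref{le:fb} and $M$ is
  a martingale with stationary ergodic increments and variance $2t\cE(\chi)$.
  By $C$-tightness, the convergence is uniform on bounded time intervals. By
  uniform integrability, we also have
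  \begin{equation}\label{eq:L2}
    \dE(M_t+I_t)^2=o(t).
  \end{equation}

  \emph{Uniqueness and energy.} For the difference of two solutions $I=0$, so
  that \eqref{eq:L2} forces its energy to vanish. In general \eqref{eq:L2} gives
  $\dE I_t^2/(2t)\to\cE(\chi)$. We conclude by letting $\ep\to0$ in the identity
  \[
  \langle\theta\,\na\chi_\ep\rangle
  =\frac{\ep^2}2\int_0^\infty\!e^{-\ep t}\,\dE I_t^2\,dt .\qedhere
  \]
\end{proof}

\section{Dispersion at large P\'eclet number}\label{se:disp}

\begin{theorem}[FCLT and Saffman's law]\label{th:main}
  Under Assumption \ref{as}, for every $\ka\in(0,1]$ there is a matrix $D(\ka)$
  such that \eqref{eq:FCLT} holds, for the topology of locally uniform
  convergence. There is a matrix $D_*$, positive definite on $U^\perp$, such that
  \[
  D(\ka)=\gamma\log(1/\ka)\,U\otimes U+D_*+o(1)\quad\text{as }\ka\to0,
  \]
  where $\gamma\in(0,\infty)$ is given by \eqref{eq:gamma}.
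\end{theorem}

\begin{proof}
  Fix $\ell\in\dR^d$ and set $U_\ell:=U\cdot\ell$. Since
  $U_\ell v=\ell\cdot\bar q$, Lemma \ref{le:source} gives
  \[
  U_\ell V-\cL(\ell\cdot x)=\dv\theta^\ka .
  \]
  Let $\chi^\ka$ be the corresponding corrector and let
  $f:=\ell\cdot x+\chi^\ka$, so that $\cL f=U_\ell V$. Extend $f$ to each tube
  by solving $Lf=U_\ell$. By \eqref{eq:tube}, the equation $\cL f=U_\ell V$ is
  exactly the gluing condition at the nodes. Thus $f(X_t)-U_\ell t$ is a local
  martingale with bracket $2\ka\int_0^tf'(X_r)^2dr$.

  It follows that $N_t:=f(Y_t)-U_\ell T_t$ is a martingale with stationary
  ergodic increments. We compute its variance from the occupation measure
  $\pi^{-1}Ak\,dz$ of one move. The kernels $k$ of the two orientations of a
  tube add up to $1$, so that
  \[
  \dE N_t^2=2t\,\Big\langle\ka A\int_0^1\!f'^2dz\Big\rangle
  =:2tv\;\ell\cdot D(\ka)\ell .
  \]
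  On a tube,
  \[
  f'(z)=\frac{U_\ell A}q+\Big(\na f-\frac{U_\ell A}q\Big)
  \frac{\alpha e^{-\alpha z}}{1-e^{-\alpha}} .
  \]
  The last factor has integral $1$, and its square has integral $s/(\ka A)$.
  Hence $\ka A\int_0^1f'^2=\ka A(\na f)^2+(s-\ka A)(\na f-U_\ell A/q)^2$. With
  \eqref{eq:sbeta} we obtain
  \begin{equation}\label{eq:D}
    v\;\ell\cdot D(\ka)\ell
    =\cE(f)-2U_\ell\langle A\beta\,\na f\rangle
    +U_\ell^2\langle A^2\beta/q\rangle ,
  \end{equation}
  which is finite because $0\leq\beta/q\leq C/\ka$.

  We have $\ell\cdot(X_{T_t}-UT_t)=N_t-\chi^\ka(Y_t)$. The martingale satisfies
  the functional central limit theorem, and the corrector is negligible by
  Proposition \ref{pr:poisson}. For $\ell=U$, the jumps of both $N$ and $f(Y)$
  are square integrable, hence so are those of $T$. The largest jump of $T$ up
  to time $n$ is therefore $o(\sqrt n)$. During a move the tracer stays within
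  distance $1$ of a node, and $T_t/t\to v$. A time change gives \eqref{eq:FCLT}.

  We now let $\ka\to0$ in \eqref{eq:D}. By \eqref{eq:energy} and Lemma
  \ref{le:detour}, $\na\chi^\ka$ is bounded in $\dL^{5/4}$. The rates and
  $\theta^\ka$ converge in $\dL^5$, and $s\geq|q|/2$. Every weak limit point is
  thus a finite energy solution for $\ka=0$, with mean zero. By uniqueness,
  $\na\chi^\ka$ converges weakly to $\na\chi^0$. By \eqref{eq:energy},
  \[
  \cE(f)=\cE(\ell\cdot x)
  +\big\langle\big(2s\na(\ell\cdot x)+\theta^\ka\big)\na\chi^\ka\big\rangle .
  \]
  Hence the first two terms of \eqref{eq:D} converge to their values at $\ka=0$.

  For the third term, condition on $\om_e$, and let $g$ be the density of
  Proposition \ref{pr:dens}. Regard $\beta$ as a function of $\alpha$. It is
  odd, it is $O(\alpha)$ at zero, and it is $\frac12+O(1/\alpha)$ at $+\infty$.
  So there is a numerical constant $c_0$ such that
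  \begin{align*}
    \int\frac{\beta(y/(\ka A))}y\,g(y)\,dy
    &=g(0)\Big(\log\frac1{\ka A}+c_0+o(1)\Big)\\
    &\quad+\int\frac{\beta(y/(\ka A))}y\big(g(y)-g(0)\one_{|y|\leq1}\big)\,dy .
  \end{align*}
  The last integral converges as $\ka\to0$ and is bounded by
  $C(1+\|g\|_{C^{1/2}})$. By dominated convergence,
  $\langle A^2\beta/q\rangle-v\gamma\log(1/\ka)$ has a finite limit. This proves
  the expansion.

  Finally, if $U_\ell=0$, then $v\,\ell\cdot D_*\ell$ is the value of $\cE(f)$
  at $\ka=0$. Since $\dE\na f=\ell$, Lemma \ref{le:detour} shows that it is at
  least $c|\ell|^2$.
\end{proof}

\begin{remark}[Saffman's constant]
  In Saffman's approximation $A=1$, and the current is uniform on
  $[-3|U|,3|U|]$. Inserting this law in \eqref{eq:gamma} gives his formula
  $D_L\sim\frac16|U|\log\Pe$. Theorem \ref{th:main} shows that, at leading
  order, only the density at zero has to be corrected. The correlations of the
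  flow enter through $D_*$.
\end{remark}

\section{Anomalous rate without molecular diffusion}\label{se:anom}

\begin{theorem}[FCLT at infinite P\'eclet number]\label{th:anomalous}
  Under Assumption \ref{as}, let $\ka=0$ and let $B$ be a standard real Brownian
  motion. Then, for the topology of locally uniform convergence,
  \[
  \Big(\frac{X_{nt}-Unt}{\sqrt{n\log n}}\Big)_{t\geq0}
  \overset{\text{law}}{\underset{n\to\infty}{\longrightarrow}}
  \big(\sqrt\gamma\,B_t\,U\big)_{t\geq0}.
  \]
  The projection of $(X_{nt}/\sqrt n)_{t\geq0}$ on $U^\perp$ converges to a
  Brownian motion whose covariance is the restriction of $2D_*$ to $U^\perp$.
\end{theorem}

The bracket of the relevant martingale is carried by rarer and rarer tubes, so
that the ergodic theorem does not apply to it. We need a law of large numbers
for the visits to these tubes. Fix an oriented edge $e$ with origin $0$, and set
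\[
\phi_\de(x):=\de^{-1}A_{x+e}^2\,\one_{\{0<q_{x+e}\leq\de\}},\qquad0<\de\leq1 .
\]
By Proposition \ref{pr:dens}, $\dE\phi_\de\leq C$.

\begin{lemma}[Decorrelation of the stagnant tubes]\label{le:decor}
  For every $\ep>0$, the field $\phi_\de$ is the sum of a field of $\dL^1$ norm
  at most $\ep$ and of two stationary fields $\psi_\de$, each of which satisfies
  $0\leq\psi_\de\leq\phi_\de$ and
  \[
  \lim_{|x|\to\infty}\ \sup_{0<\de\leq1}
  \big|\mathrm{Cov}(\psi_\de(0),\psi_\de(x))\big|=0 .
  \]
\end{lemma}

\begin{proof}
  Let $f,f'$ and $m_e$ be as in the proof of Proposition \ref{pr:dens}.
  Integrating over $\om_f$ or $\om_{f'}$ with the help of \eqref{eq:fiber}, we
  get
  \[
  \dE\big[\phi_\de(0);\,m_e\notin[1/a,a]\big]
  \leq C\,\dE\big[m_e^{-1};\,m_e\notin[C/a,a/C]\big],
  \]
  which is at most $\ep$ for large $a$. By a partition of unity and by symmetry,
  it suffices to consider $\psi_\de(0)=\phi_\de(0)\,w(J_f,J_{f'})$, where
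  $0\leq w\leq1$ is continuous with compact support in $\{J_f\neq0\}$. Let
  $\Psi_\de(0)$ be its conditional expectation given all conductances but
  $\om_f$. A change of variable gives
  \[
  \Psi_\de(0)=\frac1\de\int_0^\de\!h(y)\,dy,\qquad
  h(y):=\frac{A_e^2\,w\,\rho(\om_f)}{|\partial q_e/\partial\om_f|}\bigg|_{q_e=y},
  \]
  with $h(y)=0$ if the value $y$ is not attained. The random function $h$ is
  bounded by a constant, by Lemma \ref{le:adj}. It is continuous because $\rho$
  vanishes at $\lambda$ and $1$. Hence $\{\Psi_\de(0)\}_{0<\de\leq1}$ is
  relatively compact in $\dL^2$. As the shifts are mixing,
  $\mathrm{Cov}(\Psi_\de(0),\Psi_\de(x))\to0$ uniformly in $\de$.

  It remains to compare $\psi_\de(0)\psi_\de(x)$ with $\Psi_\de(0)\Psi_\de(x)$.
  Freeze all conductances but $(\om_f,\om_{x+f})\in[\lambda,1]^2$, with $|x|$
  large. By \eqref{eq:rank} and \eqref{eq:green}, both products vanish unless
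  $|J_f|$ and $|J_{x+f}|$ stay in a fixed compact subset of $(0,\infty)$ on the
  whole square. In that case, varying $\om_{x+f}$ changes $q_e$, $J_f$, $J_{f'}$
  and $\partial q_e/\partial\om_f$ by $O(|x|^{2-d})$, and the same holds with
  the two places exchanged. The map $(\om_f,\om_{x+f})\mapsto(q_e,q_{x+e})$ is
  therefore $O(|x|^{2-d})$-close in $C^1$ to a product of two maps whose
  derivatives are Lipschitz, and bounded above and below in modulus. It is
  injective, and the weighted density of its image is within $o(1)$ of the
  product of the two functions $h$, uniformly. This includes the boundary of the
  image, where the factors $\rho$ are $o(1)$. Averaging over $[0,\de]^2$ gives
  $\dE[\psi_\de(0)\psi_\de(x)]=\dE[\Psi_\de(0)\Psi_\de(x)]+o(1)$, uniformly in
  $\de$.
\end{proof}

\begin{lemma}[Visits to the stagnant tubes]\label{le:lln}
  For every $t>0$,
  \[
  \lim_{n\to\infty}\ \sup_{n^{-1/2}\leq\de\leq1}
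  \dE\Big|\frac1{nt}\int_0^{nt}\!\phi_\de(Y_r)\,dr-\dE\phi_\de(0)\Big|=0 .
  \]
\end{lemma}

\begin{proof}
  By stationarity, a time average has an $\dL^1$ norm at most that of the field.
  We may thus replace $\phi_\de$ by one of the fields $\psi=\psi_\de$ of Lemma
  \ref{le:decor}. For a power of two $b$, let $\psi^b(x)$ be the average of
  $\psi$ over $x+[0,b)^d$. Since $\dE\psi^2\leq C/\de$, that lemma gives, for
  every $\ep>0$,
  \[
  \mathrm{Var}(\psi^b)\leq\ep+C_\ep(\de b^d)^{-1}.
  \]
  Let $R$ be the first power of two with $\de R^d\geq C_\ep/\ep$. Then
  $\dE|\psi^R-\dE\psi|\leq\sqrt{2\ep}$, and it remains to treat $\psi-\psi^R$.
  The constants below may depend on $\ep$ and on the choice of $\psi$.

  For $b<R$ we have $\|\psi^b\|_2^2\leq C(\de b^d)^{-1}$ and
  $\|\psi^b\|_\infty\leq1/\de$, so that $\|\psi^b\|_5\leq
  C\de^{-4/5}b^{-d/5}$. The field $\psi^b-\psi^{2b}$ is an average of
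  differences between $\psi^b$ and its translates by at most $db$ steps. It is
  thus the divergence of a flow of $\dL^5$ norm at most $Cb\|\psi^b\|_5$. Since
  $d\geq3$ and $R\leq C\de^{-1/3}$, we obtain $\psi-\psi^R=\dv\theta$ with
  \[
  \|\theta\|_5\leq C\de^{-4/5}R^{2/5}\leq C\de^{-14/15}\leq Cn^{7/15}.
  \]
  By Lemma \ref{le:fb}, the time average of $\psi-\psi^R$ is $O(n^{-1/30})$ in
  $\dL^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:anomalous}]
  For $\ell\perp U$, the process $f(Y_t)$ in the proof of Theorem \ref{th:main}
  is a martingale also for $\ka=0$, with variance
  $2t\cE(f)=2tv\,\ell\cdot D_*\ell$. This gives the second statement.

  For the first one, let $N_t:=T_t-\int_0^tV(Y_r)\,dr$. Then
  \[
  X_{T_t}-UT_t=(Y_t-t\bar q)-U\int_0^t\!(V(Y_r)-v)\,dr-UN_t .
  \]
  On the time scale $n$, the first two terms are of order $\sqrt n$, by
  \eqref{eq:tight} and Lemmas \ref{le:fb} and \ref{le:source}. The martingale
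  $N$ is the compensated sum of jumps of size $A/q$, which occur at rate $q$
  across each outgoing tube. By Proposition \ref{pr:dens}, the part of $N$ due
  to tubes with $q\leq n^{-1/2}$ has an expected total variation $O(\sqrt n)$
  over a time of order $n$. The other part has jumps at most $\sqrt n$, and its
  bracket is the time integral of
  \[
  \sum_{y\sim x}\frac{A_{xy}^2}{q(x,y)}\one_{\{q(x,y)>n^{-1/2}\}}
  =\sum_e\int_{n^{-1/2}}^1\phi_\de(x)\,\frac{d\de}\de+O(1)
  \]
  at $x=Y_r$. Here $e$ runs over the $2d$ edges with origin $0$, and the error
  is bounded in $\dL^1$. As $\de\to0$ we have
  $\sum_e\dE\phi_\de(0)\to2v\gamma$. By Lemma \ref{le:lln}, the bracket at time
  $nt$, divided by $n\log n$, converges to $v\gamma t$ in $\dL^1$. Rebolledo's
  theorem \cite{Reb} shows that $(N_{nt}/\sqrt{n\log n})_{t\geq0}$ converges to
  $\sqrt{v\gamma}\,B$.

  Finally, $T_t/t\to v$. The expected number of jumps of $T$ larger than
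  $\ep\sqrt{n\log n}$ up to time $n$ is at most $C/(\ep^2\log n)$, again by
  Proposition \ref{pr:dens}. We conclude by a time change.
\end{proof}

\begin{remark}[What is left open]
  Our limit theorems are averaged over the network. We do not treat $d=2$, where
  Theorem \ref{th:GO} and Lemmas \ref{le:joint} and \ref{le:source} are not
  available. Nor do we treat conductances which are not bounded away from zero.
\end{remark}

\begin{thebibliography}{AKRW86}

\bibitem[AN19]{AN} S. Andres and S. Neukamm, \emph{Berry--Esseen theorem and
quantitative homogenization for the random conductance model with degenerate
conductances}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{7} (2019).

\bibitem[AKRW86]{AKRW} L. de Arcangelis, J. Koplik, S. Redner and D. Wilkinson,
\emph{Hydrodynamic dispersion in network models of porous media}, Phys. Rev.
Lett. \textbf{57} (1986).

\bibitem[AS16]{AS} S. Armstrong and C. Smart, \emph{Quantitative stochastic
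homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{49} (2016).

\bibitem[AL87]{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the
theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

\bibitem[BMB04]{BMB} B. Bijeljic, A. Muggeridge and M. Blunt, \emph{Pore-scale
modeling of longitudinal dispersion}, Water Resour. Res. \textbf{40} (2004).

\bibitem[BG90]{BG} J.-P. Bouchaud and A. Georges, \emph{Anomalous diffusion in
disordered media: statistical mechanisms, models and physical applications},
Phys. Rep. \textbf{195} (1990).

\bibitem[CCG12]{CCG} P. Cattiaux, D. Chafa\"{\i} and A. Guillin, \emph{Central
limit theorems for additive functionals of ergodic Markov diffusions processes},
ALEA Lat. Am. J. Probab. Math. Stat. \textbf{9} (2012).

\bibitem[Del99]{Del} T. Delmotte, \emph{Parabolic Harnack inequality and
estimates of Markov chains on graphs}, Rev. Mat. Iberoam. \textbf{15} (1999).

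\bibitem[DGO20]{DGO} M. Duerinckx, A. Gloria and F. Otto, \emph{The structure of
fluctuations in stochastic homogenization}, Comm. Math. Phys. \textbf{377}
(2020).

\bibitem[FK99]{FK} A. Fannjiang and T. Komorowski, \emph{An invariance principle
for diffusion in turbulence}, Ann. Probab. \textbf{27} (1999).

\bibitem[Feh24]{Feh} B. Fehrman, \emph{Stochastic homogenization with space-time
ergodic divergence-free drift}, Ann. Probab. \textbf{52} (2024).

\bibitem[FS00]{FS} M. Freidlin and S.-J. Sheu, \emph{Diffusion processes on
graphs: stochastic differential equations, large deviation principle}, Probab.
Theory Related Fields \textbf{116} (2000).

\bibitem[GO11]{GO} A. Gloria and F. Otto, \emph{An optimal variance estimate in
stochastic homogenization of discrete elliptic equations}, Ann. Probab.
\textbf{39} (2011).

\bibitem[JJ58]{JJ} G. de Josselin de Jong, \emph{Longitudinal and transverse
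diffusion in granular deposits}, Trans. Amer. Geophys. Union \textbf{39} (1958).

\bibitem[KV86]{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem
for additive functionals of reversible Markov processes and applications to
simple exclusions}, Comm. Math. Phys. \textbf{104} (1986).

\bibitem[KB85]{KB} D. Koch and J. Brady, \emph{Dispersion in fixed beds}, J.
Fluid Mech. \textbf{154} (1985).

\bibitem[KLO12]{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in
Markov processes}, Springer, 2012.

\bibitem[KRW88]{KRW} J. Koplik, S. Redner and D. Wilkinson, \emph{Transport and
dispersion in random networks with percolation disorder}, Phys. Rev. A
\textbf{37} (1988).

\bibitem[KT17]{KT} G. Kozma and B. T\'oth, \emph{Central limit theorem for random
walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices}, Ann.
Probab. \textbf{45} (2017).

\bibitem[LZ88]{LZ} T. Lyons and W. Zheng, \emph{A crossing estimate for the
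canonical process on a Dirichlet space and a tightness result}, Ast\'erisque
\textbf{157--158} (1988).

\bibitem[McD89]{McD} C. McDiarmid, \emph{On the method of bounded differences},
Surveys in combinatorics, Cambridge Univ. Press, 1989.

\bibitem[PGD21]{PGD} A. Puyguiraud, P. Gouze and M. Dentz, \emph{Pore-scale
mixing and the evolution of hydrodynamic dispersion in porous media}, Phys. Rev.
Lett. \textbf{126} (2021), 164501.

\bibitem[Reb80]{Reb} R. Rebolledo, \emph{Central limit theorems for local
martingales}, Z. Wahrsch. Verw. Gebiete \textbf{51} (1980).

\bibitem[Saf59]{S59} P. G. Saffman, \emph{A theory of dispersion in a porous
medium}, J. Fluid Mech. \textbf{6} (1959).

\bibitem[Saf60]{S60} P. G. Saffman, \emph{Dispersion due to molecular diffusion
and macroscopic mixing in flow through a network of capillaries}, J. Fluid Mech.
\textbf{7} (1960).

\bibitem[Sah93]{Sah} M. Sahimi, \emph{Flow phenomena in rocks: from continuum
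models to fractals, percolation, cellular automata, and simulated annealing},
Rev. Modern Phys. \textbf{65} (1993).

\bibitem[Wu99]{Wu} L. Wu, \emph{Forward-backward martingale decomposition and
compactness results for additive functionals of stationary ergodic Markov
processes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{35} (1999).

\end{thebibliography}

\end{document}
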